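\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\title[Rigidity of a maximal action]{Second derivatives and rigidity of a maximal action on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\ac}{\mathrm{C}^{1+\mathrm{ac}}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Homeo}{Homeo}

\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{teoD}{Theorem D}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}
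\newtheorem{ex}[teo]{Example}

\begin{document}

\begin{abstract}
We prove that a $\C^2$ action of a closed surface group on the circle with maximal Euler number is $\C^2$-conjugate to a Fuchsian action. Ghys had proved this rigidity from class $\C^3$ on. Absolutely continuous derivatives are in fact enough, while derivatives of bounded variation are not. The proof identifies a Sinai--Ruelle--Bowen measure and applies to all Anosov flows in dimension three: a $\C^2$ foliation homeomorphic to a weak stable foliation is, on a finite cover, transversely projective.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a closed oriented surface $\Sigma$ of negative Euler characteristic and write $\G$ for its fundamental group. An action $\rho:\G\to\Homeo_+(S^1)$ has an Euler number, whose absolute value is at most $|\chi(\Sigma)|$ (Wood \cite{wood}). The action is \emph{maximal} if this bound is attained. The first examples are the \emph{Fuchsian} actions on the projective line $\PP^1$, given by the discrete and faithful representations $\G\to\PSL(2,\R)$.

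Up to collapsing intervals there are no others. Matsumoto \cite{matsumoto} proved that for every maximal $\rho$ there are a Fuchsian action of $\G$ on $\partial\HH^2$ and a continuous monotone map $\pi:S^1\to\partial\HH^2$ of degree one such that
$$\pi\circ\rho(\g)=\g\circ\pi\qquad\text{for all }\g\in\G.$$
Ghys \cite{ghys-euler} showed that $\pi$ is a homeomorphism when $\rho$ is of class $\C^2$.

The differentiable classification depends on the regularity. Ghys's rigidity theorem \cite{ghys-rigidite} states that a maximal action of class $\C^r$, with $r\geq3$, is $\C^r$-conjugate to a Fuchsian one. In class $\C^{1+\alpha}$ there are many other examples, such as the action on the boundary of a surface of variable negative curvature, or on the limit curve of a Hitchin representation. These results leave open the case $r=2$, which to our knowledge has not been settled since. We settle it here.

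Say that an increasing $\C^1$ diffeomorphism $f$ is of class $\ac$ if $\log f'$ is locally absolutely continuous. Its \emph{nonlinearity} $Nf=(\log f')'$ is then locally integrable. This class contains $\C^2$ and is stable under inversion and composition, with $N(f_2\circ f_1)=f_1'\cdot(Nf_2\circ f_1)+Nf_1$.

\begin{teoA}
A maximal action of class $\ac$ is conjugate to a Fuchsian action by a diffeomorphism of class $\ac$. If the action is of class $\C^r$, with $r\in\{2,3,\ldots,\infty,\omega\}$, then so is the conjugacy.
\end{teoA}

Many theorems on $\C^2$ circle diffeomorphisms, starting with Denjoy's, only need derivatives of bounded variation. Theorem D below shows that this one needs more.

We take our strategy from Potrie--Sambarino \cite{PS}. They realize the eigenvalue gaps of a Hitchin representation as the unstable Jacobian of an Anosov flow, and let Sinai--Ruelle--Bowen (SRB) theory impose an identity on them. We do the same with the derivatives of $\rho$. The identity that we obtain is Liouville's equation, whose solutions are given by M\"obius transformations.

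Theorem A gives a differentiable form of the convergence group theorem.

\begin{cor}\label{cor:conv}
Let $\Delta$ be a group of orientation preserving $\C^2$ diffeomorphisms of the circle, acting properly discontinuously and cocompactly on triples of distinct points. Then $\Delta$ is $\C^2$-conjugate to a cocompact lattice of $\PSL(2,\R)$.
\end{cor}

\subsection{Proof of Theorem A: A projective structure on the circle}

The main step concerns arbitrary Anosov flows in dimension three. A \emph{transverse structure of class $\ac$} on a transversely oriented foliation of codimension one is an atlas of topological foliation charts whose transverse coordinates differ by $\ac$ diffeomorphisms. It is \emph{projective} if they differ by M\"obius transformations. The charts are only assumed to be continuous, so the structure need not be related to the smooth structure of the manifold.

\begin{teoB}
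Let $\phi$ be a $\C^\infty$ Anosov flow on a closed $3$-manifold $M$, with oriented stable and unstable bundles. Every transverse structure of class $\ac$ on the weak stable foliation of $\phi$ is $\ac$-compatible with a projective one.
\end{teoB}

We will use the following elementary fact several times.

\begin{obs}\label{obs:lineal}
Let $0<\lambda<1$. A map $\psi$ that is differentiable at $0$ and commutes with $u\mapsto\lambda u$ is linear. Indeed $\psi(0)=0$, and $\psi(u)=\lambda^{-n}\psi(\lambda^nu)\to\psi'(0)u$.
\end{obs}

\begin{proof}[Proof of Theorem A]
We show in Proposition \ref{prop:minimal} that $\pi$ is a homeomorphism. The space of weak stable leaves of the geodesic flow of $\HH^2$ is $\partial\HH^2$. Hence $\pi^{-1}$ defines a transverse structure of class $\ac$ on the weak stable foliation of $\G\backslash T^1\HH^2$. Theorem B then gives a $\rho$-invariant projective structure on $S^1$ with $\ac$ charts.

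Take $\g\neq1$, and let $x^+$ and $x^-$ be the attracting and repelling fixed points of $\rho(\g)$. Let $D_\g$ be a developing map of the interval $S^1-\{x^-\}$. It intertwines $\rho(\g)$ with an element of $\PSL(2,\R)$ for which $D_\g(x^+)$ is attracting from both sides. This element is hyperbolic, so we can normalize $D_\g$ to have
$$D_\g(x^+)=0\quad\text{and}\quad D_\g\circ\rho(\g)=\lambda D_\g,\qquad0<\lambda<1.$$
The map $D_\g$ is finite and injective near $x^+$, and the iterates of $\rho(\g)$ bring every compact subset of $S^1-\{x^-\}$ near $x^+$. Thus $D_\g$ is a diffeomorphism onto $\R$.

It follows that the developing map $\R\to\PP^1$ of the whole circle takes the same value at two consecutive lifts of $x^-$, and maps the interval between them bijectively onto the complement of this value. The points $x^-$ are dense as $\g$ varies. The developing map therefore descends to a $\ac$ diffeomorphism $H:S^1\to\PP^1$. The action $H\rho H^{-1}$ takes values in $\PSL(2,\R)$. It is topologically conjugate to a Fuchsian action, so it is discrete and faithful.

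Suppose that $\rho$ is of class $\C^r$ with $r\geq2$. The theorem of Koenigs and Sternberg states that a $\C^r$ germ on the line with multiplier $\lambda\in(0,1)$ has a $\C^r$ linearizing coordinate (see \cite[Section 3.6]{navas}). By Remark \ref{obs:lineal}, such a coordinate for $\rho(\g)$ is a multiple of $D_\g$. So $D_\g$ is $\C^r$ near $x^+$, and by equivariance on all of $S^1-\{x^-\}$. Applying this to $\g$ and to $\g^{-1}$ shows that $H$ is $\C^r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conv}]
The group $\Delta$ is topologically conjugate to a cocompact lattice \cite{tukia,gabai,CJ}. It thus contains a normal surface subgroup $\G$ of finite index whose action is maximal. By Theorem A we may assume that $\G\subset\PSL(2,\R)$. An element $\delta\in\Delta$ conjugates a hyperbolic element of $\G$ to another one with the same multiplier. Remark \ref{obs:lineal} shows that $\delta$ is a M\"obius transformation.
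\end{proof}

\subsection{Theorem B: Finding an SRB measure}

In the setting of Theorem B, the manifold $M$ is covered by \emph{boxes}. These are charts $(x,y,t)\in I\times J\times L$ in which the flow translates $t$, the function $x$ is a transverse coordinate of the given structure, and $y$ is constant on weak unstable plaques (see Section \ref{section:flows}). A change of boxes is locally of the form
\begin{equation}\label{eq:cambio}
(\bar x,\bar y,\bar t)=\Phi(x,y,t)=\big(f(x),\,k(y),\,t+\theta(x,y)\big).
\end{equation}

We construct a flow-invariant affine structure on the unstable leaves. In a box it is described by the nonlinearity $A(\cdot,y)$ of an affine coordinate. We show that $A$ has bounded variation in $y$, so that its derivative is an invariant signed measure. This measure is absolutely continuous transversely to the weak stable foliation. The SRB principle then determines its conditional measures on unstable leaves, which is equation \eqref{eq:liouville} below.

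\begin{teoC}
In the setting of Theorem B, one can attach to every box a function $A:I\times J\to\R$ such that $y\mapsto A(\cdot,y)$ is a continuous path in $L^1(I)$, and such that under a change of boxes
\begin{equation}\label{eq:regla}
A(x,y)=f'(x)\,\bar A(f(x),k(y))+Nf(x)
\end{equation}
for every $y$ and almost every $x$. Choose $x_0\in I$ and put
$$G(x,y)=\exp\int_{x_0}^xA(u,y)\,du.$$
Every point of $M$ lies in a box for which there is a finite signed measure $\nu$ on $J$, without atoms, such that for all $y_0,y\in J$ and almost every $x$
\begin{equation}\label{eq:liouville}
A(x,y)-A(x,y_0)=\int_{y_0}^yG(x,\cdot)\,d\nu.
\end{equation}
\end{teoC}

Sections \ref{section:flows} to \ref{section:srb} contain the proof. Equation \eqref{eq:liouville} is an integrated form of Liouville's equation $\partial_x\partial_y\log G=G\nu$, and it can be solved without any further regularity.

\begin{proof}[Proof of Theorem B]
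In a box, let $\psi_y(x)=\int_{x_0}^xG(u,y)\,du$. This is a $\ac$ diffeomorphism with $N\psi_y=A(\cdot,y)$. By \eqref{eq:regla}, the maps $\psi_y$ and $\bar\psi_{k(y)}\circ f$ have the same nonlinearity, so they differ by an affine map. It is therefore enough to show that $\psi_y\circ\psi_{y_0}^{-1}$ is a M\"obius transformation in each box where \eqref{eq:liouville} holds. The functions $\psi_y$ of these boxes will then form a projective atlas.

Taking $\psi_{y_0}$ as transverse coordinate divides both sides of \eqref{eq:liouville} by $G(x,y_0)$. We may thus assume that $\psi_{y_0}$ is the identity and $A(\cdot,y_0)=0$. Let $B(x,y)$ be the right hand side of \eqref{eq:liouville}. It is a continuous function, and $B(\cdot,y)=A(\cdot,y)$ almost everywhere for each $y$. Hence $G$ is differentiable in $x$, with continuous derivative $\partial_xG=BG$. Differentiating under the integral gives
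$$\partial_xB(x,y)=\int_{y_0}^yB(x,\cdot)\,G(x,\cdot)\,d\nu=\int_{y_0}^yB(x,\cdot)\,dB(x,\cdot)=\tfrac12B(x,y)^2.$$
The last equality holds because $B(x,\cdot)$ is continuous, has bounded variation and vanishes at $y_0$. Thus $\psi_y$ is of class $\C^3$, and its Schwarzian derivative $\partial_xB-\frac12B^2$ is zero.
\end{proof}

\subsection{Further consequences}

Barbot \cite{barbot} proved that a $3$-dimensional Anosov flow with transversely projective weak stable foliation is, up to finite covers and orbit equivalence, a geodesic flow or a suspension. A homeomorphism onto a $\C^2$ foliation pulls back a transverse structure of class $\C^2$. Applying Theorem B on a finite cover, we get the following.

\begin{cor}
Suppose that the weak stable foliation of a smooth Anosov flow on a closed $3$-manifold is homeomorphic to a $\C^2$ foliation. Then, up to finite covers, the flow is orbit equivalent to the geodesic flow of a hyperbolic surface or to the suspension of a toral automorphism. In particular the manifold is not hyperbolic.
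\end{cor}

In Section \ref{section:bv} we check that absolute continuity cannot be weakened to bounded variation in Theorem A, even with a H\"older condition added.

\begin{teoD}
For every $\alpha<1$ there is a maximal action of class $\C^{1+\alpha}$, with derivatives of bounded variation, that is not $\C^1$-conjugate to a Fuchsian action.
\end{teoD}

\subsection{Historical comments}

The closest earlier work is Ghys \cite{ghys-deformations,ghys-rigidite}; see also Asaoka \cite{asaoka}. The plan of building a transverse projective structure from affine structures on unstable leaves is due to Ghys. Our proof does not use his theorems, and it does not need to know beforehand that the fixed points of $\rho(\g)$ are hyperbolic.

There are rigidity theorems below class $\C^2$ when the regularity of the foliation is measured in the smooth structure of a smooth flow. These are due to Hurder--Katok \cite{HK} for volume preserving flows, and to Ghys \cite{ghys-rigidite} for foliations of class $\C^{1,1}$. In that situation the unstable leaves are smooth transversals on which the flow acts smoothly. An abstract $\C^2$ action provides no such transversals. For hyperbolic diffeomorphisms of surfaces, a related rigidity theorem was proved by Pinto--Rand \cite{PR}.

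Potrie--Sambarino \cite[Theorem D]{PS} prove that a Hitchin representation with smooth limit curve is Fuchsian. They obtain an invariant volume from a lemma of Ghys, and SRB theory turns it into a relation between eigenvalues. Our signed measure replaces that volume, and constructing it from integrable second derivatives is the main new step. The argument that identifies its conditional measures is classical, see Bowen--Ruelle \cite{BR} and Pesin--Sinai \cite{PeS}.

The actions used for Theorem D are well known. They belong to the correspondence between H\"older cocycles and $\C^{1+\alpha}$ structures, for which see Cawley \cite{cawley} and Ledrappier \cite{ledrappier}. If the derivative is allowed to jump, there are also Ghys's piecewise linear maximal actions \cite{ghys-gv}.

\section{Flows along a foliation}\label{section:flows}

The first half of the proof only uses that the flow contracts along the leaves of a foliation. We work in that generality, so as to include maximal actions that are not yet known to be minimal.

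\subsection{Leafwise contracting flows}

Let $M$ be a closed topological $3$-manifold with a maximal atlas of charts $(x,y,t)$ whose changes are locally of the form \eqref{eq:cambio}, where:
\begin{itemize}
\item[-] $f$ is an increasing diffeomorphism of class $\ac$;
\item[-] $k$ is an increasing diffeomorphism of class $\C^1$;
\item[-] $\theta$ and $\partial_y\theta$ are continuous.
\end{itemize}
A \emph{box} is the restriction of a chart to a relatively compact product of open intervals $I\times J\times L$.

The level sets of $x$ are the plaques of a foliation $\F$ with $\C^1$ leaves. The vector field $X=\partial_t$ is well defined and generates a flow $\phi=(\phi_s)_{s\in\R}$. If $\kappa$ is a chart, then so is $\kappa\circ\phi_s$.

\begin{defi}
The flow $\phi$ is \emph{leafwise contracting} if there are constants $C,c>0$ and a vector field $Y$ tangent to $\F$ with the following properties. In each chart $Y=p\,\partial_y+q\,\partial_t$, where $p$ and $q$ are continuous and $p>0$. Moreover, for all $s\geq0$,
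$$d\phi_s(Y)=j_s\cdot(Y\circ\phi_s)\qquad\text{with}\quad0<j_s\leq Ce^{-cs}.$$
\end{defi}

\begin{ex}\label{ex:anosov}
Let $\phi$ be as in Theorem B. Its two weak foliations have codimension one, hence are of class $\C^1$ (see \cite{HPS,hasselblatt}). On a small smooth section choose $\C^1$ coordinates $(x',y)$, compatible with the orientations, with $x'$ constant on weak stable plaques and $y$ constant on weak unstable plaques. Let $t$ be the flow time from the section. Finally replace $x'$ by a coordinate $x$ of the given transverse structure, which is an increasing continuous function of $x'$. This gives an atlas as above. The flow is leafwise contracting, with $Y$ the positive unit vector of the strong stable bundle.
\end{ex}

\begin{ex}\label{ex:susp}
Let $\rho$ be a maximal action of class $\ac$, let $\pi$ be Matsumoto's semi-conjugacy, and put $M=\G\backslash(\HH^2\times S^1)$. Given $(z,x)$, let $y\in\partial\HH^2$ be the backward endpoint of the geodesic through $z$ with forward endpoint $\pi(x)$. Let $t$ be the value at $z$ of the Busemann function of $y$, normalized at a base point. This identifies $\HH^2\times S^1$ with
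$$\{(x,y)\in S^1\times\partial\HH^2:\pi(x)\neq y\}\times\R.$$
Here $\g$ acts by $(x,y,t)\mapsto(\rho(\g)x,\g y,t+\theta_\g(y))$, with $\theta_\g$ smooth. The map $(x,y,t)\mapsto(\pi(x),y,t)$ sends each leaf diffeomorphically onto a weak stable leaf of $T^1\HH^2$, and sends $\phi$ to the geodesic flow. Pulling back the stable horocyclic vector field shows that $\phi$ is leafwise contracting, with $j_s=e^{-s}$.
\end{ex}

\subsection{Transverse forms and connections}

Assume from now on that $\phi$ is leafwise contracting. Consider objects given in each chart by a function that is locally integrable for $dx\,dy\,dt$. Such an object is a \emph{transverse form} $\omega$, or a \emph{connection} $a$, if under \eqref{eq:cambio} it satisfies, respectively,
$$\omega=f'\cdot(\bar\omega\circ\Phi)\qquad\text{or}\qquad a=f'\cdot(\bar a\circ\Phi)+Nf$$
almost everywhere. The difference of two connections is a transverse form.

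The map $\Phi$ multiplies Lebesgue measure by $f'k'$, and $\bar p\circ\Phi=k'p$. Therefore the measure $|\omega|\,p^{-1}dx\,dy\,dt$ does not depend on the chart. We set
$$\|\omega\|=\int_M|\omega|\,p^{-1}\,dx\,dy\,dt.$$
With this norm the transverse forms are a Banach space. Convergence in it implies $L^1$ convergence in every box.

Write $T_s$ for the push-forward by $\phi_s$ of transverse forms and of connections. That is, the expression of $T_s\omega$ in a chart $\kappa$ is the expression of $\omega$ in $\kappa\circ\phi_s$.

\begin{lema}\label{lema:normas}
For every transverse form $\omega$ and every $s\geq0$ one has $\|T_s\omega\|\leq Ce^{-cs}\|\omega\|$. There is a connection $a$, of class $\C^1$ on almost every plaque, such that the derivatives $X(T_sa)$ and $Y(T_sa)$ are transverse forms whose norms are bounded for $s\geq0$.
\end{lema}

\begin{proof}
Put $\hat\jmath_s=j_s\circ\phi_{-s}$. If the $\partial_y$-component of $Y$ has expression $p$ in the chart $\kappa$, then it has expression $\hat\jmath_s\,p$ in the chart $\kappa\circ\phi_s$. Computing the norm in the latter charts gives
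\begin{equation}\label{eq:norma}
\|\omega\|=\big\|\hat\jmath_s^{\,-1}\,T_s\omega\big\|.
\end{equation}
This proves the first statement.

Cover $M$ by finitely many boxes. Take a bump function in each, smooth in the coordinates of that box, and normalize them to obtain a partition of unity $(\chi_i)$. In every chart the functions $\chi_i$, $\partial_y\chi_i$ and $\partial_t\chi_i$ are continuous. Let $a_i$ be the connection on the $i$-th box whose expression in that box is zero, and put $a=\sum\chi_ia_i$.

In any chart, $a$ is locally a finite sum $\sum\chi_i(x,y,t)\,n_i(x)$, where each $n_i$ is a nonlinearity and hence integrable. The same holds for $T_sa$. Differentiating along $\F$ removes the term $Nf$ from the transformation rule, so $X(T_sa)$ and $Y(T_sa)$ are transverse forms. The flow preserves $X$ and pushes $Y$ forward to $\hat\jmath_sY$. Thus
$$X(T_sa)=T_s(Xa)\qquad\text{and}\qquad Y(T_sa)=\hat\jmath_s^{\,-1}\,T_s(Ya).$$
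The first has norm at most $C\|Xa\|$. By \eqref{eq:norma}, the second has norm exactly $\|Ya\|$.
\end{proof}

\section{The invariant connection}\label{section:conexion}

The first estimate of Lemma \ref{lema:normas} makes $T_sa$ converge. The bounds on its derivatives control the variation of the limit.

\begin{prop}\label{prop:conexion}
A leafwise contracting flow has a unique invariant connection $A$. In every box it is represented by a measurable function $A(x,y)$ that is right continuous in $y$ for almost every $x$, and that satisfies
\begin{equation}\label{eq:bv}
\int_I\Big(\sup_J|A(x,\cdot)|+\Var_JA(x,\cdot)\Big)\,dx<\infty.
\end{equation}
These representatives satisfy \eqref{eq:regla} for almost every $x$ and all $y$.
\end{prop}

\begin{proof}
Let $a$ be given by Lemma \ref{lema:normas}. The forms $T_{n+1}a-T_na=T_n(T_1a-a)$ have exponentially decreasing norms, so $T_na$ converges exponentially fast to a connection $A$ fixed by $T_1$. The only transverse form fixed by $T_1$ is zero, so $A$ is the only connection fixed by $T_1$. Since $T_sA$ is also fixed by $T_1$, we get $T_sA=A$ for all $s$. In a box, $A$ therefore agrees almost everywhere with a function of $(x,y)$.

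We have $\partial_y=p^{-1}(Y-qX)$, and the functions $p^{\pm1}$ and $q$ are bounded on a box. Lemma \ref{lema:normas} then gives
$$\sup_n\int_{I\times L}\Var_J\big(T_na(x,\cdot,t)\big)\,dx\,dt=\sup_n\int_{I\times J\times L}|\partial_yT_na|\,dx\,dy\,dt<\infty.$$
For almost every $(x,t)$, the functions $T_na(x,\cdot,t)$ converge to $A(x,\cdot)$ in $L^1(J)$. The essential variation is lower semicontinuous in $L^1(J)$. By Fatou's lemma, the essential variation of $A(x,\cdot)$ is thus an integrable function of $x$.

Replace $A(x,y)$ by $\lim_{\varepsilon\downarrow0}\varepsilon^{-1}\int_y^{y+\varepsilon}A(x,\cdot)$. For almost every $x$ this is the right continuous representative, whose variation equals the essential variation. Its supremum norm is at most its variation plus the mean of its absolute value, and \eqref{eq:bv} follows. Finally, \eqref{eq:regla} holds almost everywhere, and for almost every $x$ both sides are right continuous in $y$.
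\end{proof}

\subsection{Absence of wandering intervals}

Estimate \eqref{eq:bv} bounds the distortion of a maximal action. This gives the following extension of Ghys's theorem \cite{ghys-euler}.

\begin{prop}\label{prop:minimal}
If $\rho$ is a maximal action of class $\ac$, then $\pi$ is a homeomorphism.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:conexion} to Example \ref{ex:susp} and lift $A$ to $\HH^2\times S^1$. We obtain a function $A(x,y)$, defined for almost every $x\in S^1=\R/\mathbb Z$ and all $y\neq\pi(x)$, such that
\begin{equation}\label{eq:equiv}
N\rho(\g)(x)=A(x,y)-\rho(\g)'(x)\,A(\rho(\g)x,\g y).
\end{equation}
By \eqref{eq:bv}, the integrals $\int_I|A(x,y)|\,dx$ are bounded for $y\in J$ whenever $I$ and $J$ are compact and $\pi(I)\cap J=\emptyset$.

Suppose that $Z=\pi^{-1}(\xi)$ is an interval of positive length. Choose $\eta\neq\xi$ and points $z_n$ that tend to $\xi$ along the geodesic from $\eta$ to $\xi$. Choose $\g_n\in\G$ with $\g_nz_n$ bounded. After passing to a subsequence, $\g_n(\xi,\eta)$ converges to a pair $(\xi_\infty,\eta_\infty)$ of distinct points, and $\g_n^{-1}$ converges to the constant $\xi$ uniformly on compact subsets of $\partial\HH^2-\{\eta_\infty\}$.

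Let $K$ be a closed arc that avoids $\eta_\infty$ and contains $\xi_\infty$ in its interior. Put $I=\pi^{-1}(K)$ and $f_n=\rho(\g_n^{-1})$. For large $n$ the interval $f_n(I)=\pi^{-1}(\g_n^{-1}K)$ contains $Z$, and the length of $f_n(I)-Z$ tends to zero. Equation \eqref{eq:equiv} gives
$$\int_I|Nf_n|\leq\int_I|A(x,\g_n\eta)|\,dx+\int_{f_n(I)}|A(x,\eta)|\,dx,$$
and the right hand side is bounded for large $n$. The oscillation of $\log f_n'$ on $I$ is therefore bounded. Since $f_n(I)\supset Z$, the derivatives $f_n'$ are bounded below on $I$ by a positive constant.

Now let $K'\subset K$ be a nondegenerate closed arc that avoids $\xi_\infty$. The intervals $f_n(\pi^{-1}K')$ have length bounded below. For large $n$ they are contained in $f_n(I)-Z$, which is a contradiction.
\end{proof}

\section{Theorem C: The SRB measure associated to $A$}\label{section:srb}

In this section $\phi$ is an Anosov flow as in Example \ref{ex:anosov}, and $A$ is its invariant connection. In a box, let $\mu_x$ be the Stieltjes measure of $A(x,\cdot)$. By \eqref{eq:bv}, the formula
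$$\int F\,d\mu=\int_I\int_JF(x,y)\,d\mu_x(y)\,dx$$
defines a finite signed measure $\mu$ on $I\times J$.

The term $Nf(x)$ in \eqref{eq:regla} does not depend on $y$, so $k_*\mu_x=f'(x)\,\bar\mu_{f(x)}$. Hence $(f,k)$ sends $\mu$ to $\bar\mu$. The measures $\mu\otimes dt$ therefore glue to a finite signed measure $m$ on $M$. It is $\phi$-invariant, because $A$ has the same expression in the charts $\kappa$ and $\kappa\circ\phi_s$. Its total variation $|m|$ is also invariant, and gives no mass to any plaque of $\F$.

\subsection{Affine structures on unstable leaves}

\begin{lema}\label{lema:horizontal}
In every box, $|\mu|(I\times\{y\})=0$ for all $y\in J$.
\end{lema}

\begin{proof}
Otherwise there are a compact strong unstable segment $\sigma$ and $\varepsilon>0$ such that the strip $\phi_{[0,\varepsilon]}(\sigma)$ has positive $|m|$-mass. Its images under $\phi_{-s}$ all have the same mass. The length of $\phi_{-s}(\sigma)$ tends to zero, so along some sequence $s\to+\infty$ these images converge to a compact orbit segment. This segment then has positive $|m|$-mass. But it is covered by finitely many plaques of $\F$.
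\end{proof}

For $y<y'$ we have
$$\int_I|A(x,y')-A(x,y)|\,dx\leq|\mu|\big(I\times(y,y']\big).$$
By Lemma \ref{lema:horizontal}, the path $y\mapsto A(\cdot,y)$ is thus continuous in $L^1(I)$. This proves the first statement of Theorem C. It also shows that $G$ is a positive continuous function on $I\times J$.

Integrating \eqref{eq:regla}, we see that $f'(x)\,\bar G(f(x),k(y))/G(x,y)$ is locally independent of $x$. A strong unstable leaf is a line on which $y$ is locally constant and $x$ is a local coordinate. The densities $G(x,y)\,dx$ therefore determine a non-atomic Radon measure $\lambda$ on each strong unstable leaf, unique up to a constant factor. Since $A$ is invariant, the flow preserves these measures up to constant factors.

\subsection{The SRB principle}

Near a given point, the strong unstable leaves are graphs $t=\tau+\upsilon(x,y)$ over the segments $I\times\{y\}$, where $\upsilon$ is continuous and $\tau$ is a constant. After shrinking $I$ and $J$, we thus obtain continuous coordinates $(x,y,\tau)\in I\times J\times L$ on a neighborhood $U$ of the point, with the following properties:
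\begin{itemize}
\item[-] $m=\mu\otimes d\tau$;
\item[-] the sets $I\times\{y\}\times\{\tau\}$, which we call \emph{unstable plaques}, are strong unstable segments of bounded length.
\end{itemize}
We call such a neighborhood \emph{adapted}.

\begin{prop}\label{prop:srb}
Let $U$ be an adapted neighborhood. Let $F\in\C_c(I\times J)$ satisfy $\int_IF(x,y)\,G(x,y)\,dx=0$ for every $y$. Then $\int F\,d\mu=0$.
\end{prop}

\begin{proof}
Choose $\beta\in\C_c(L)$ with integral $1$. Let $\hat F$ be the continuous function on $M$ that equals $F(x,y)\beta(\tau)$ on $U$ and vanishes elsewhere. By invariance,
\begin{equation}\label{eq:inv}
\int F\,d\mu=\int\hat F\circ\phi_s\,dm\qquad\text{for all }s.
\end{equation}
We will show that the right hand side tends to zero as $s\to+\infty$.

Let $\sigma$ be a compact strong unstable segment. The $\lambda$-integral of $\hat F$ over each unstable plaque of $U$ is zero. Every such plaque that meets $\phi_s(\sigma)$ is contained in $\phi_s(\sigma)$, with at most two exceptions, which contain an endpoint. The exceptional plaques have bounded length, so their preimages under $\phi_s$ shrink to the endpoints of $\sigma$. Since $\phi_s$ preserves $\lambda$ up to a factor, we get
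$$\int_\sigma\hat F\circ\phi_s\,d\lambda\longrightarrow0.$$
The functions $\hat F\circ\phi_s$ are uniformly bounded, and step functions are dense in $L^1(\sigma,\lambda)$. Hence
\begin{equation}\label{eq:debil}
\int_\sigma(\hat F\circ\phi_s)\,w\,d\lambda\longrightarrow0\qquad\text{for every }w\in L^1(\sigma,\lambda).
\end{equation}

Partition $M$ into finitely many small Borel sets $P$. We may assume that each $P$ lies in an adapted neighborhood and that, inside this neighborhood, it projects along strong stable leaves to a relatively compact subset of a weak unstable plaque $\{y=y_0\}$. The projection has the form
$$\mathrm{pr}(x,y,\tau)=\big(x,\,y_0,\,\tau+\zeta(x,y)\big).$$
The distance between $\phi_s(z)$ and $\phi_s(\mathrm{pr}\,z)$ tends to zero uniformly for $z\in P$.

Let $E$ be a Borel subset of this weak unstable plaque that is null for $dx\,d\tau$. For almost every $x$ its slice $E_x$ is null for $d\tau$, and so is every translate of $E_x$. Since $|m|=dx\,d|\mu_x|(y)\,d\tau$, it follows that $|m|(\mathrm{pr}^{-1}E)=0$. Thus $\mathrm{pr}_*(m|_P)=w(x,\tau)\,dx\,d\tau$ for some integrable $w$. Consequently
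$$\int_P\hat F\circ\phi_s\,dm=\int\!\!\int\hat F\big(\phi_s(x,y_0,\tau)\big)\,w(x,\tau)\,dx\,d\tau+o(1).$$
On an unstable plaque, $dx$ has a positive continuous density with respect to $\lambda$. By \eqref{eq:debil}, the inner integral therefore tends to zero for almost every $\tau$. By dominated convergence so does the double integral. Summing over $P$ and using \eqref{eq:inv} gives the result.
\end{proof}

\subsection{Proof of Theorem C}

It remains to prove \eqref{eq:liouville}, and we do so when $I\times J$ comes from an adapted neighborhood. Fix a nonzero function $b\geq0$ in $\C_c(I)$ and put
$$e(x,y)=b(x)\Big/\int_Ib(u)\,G(u,y)\,du.$$
Let $\nu$ be the projection of the measure $e\mu$ to $J$. It is finite, because $\log G$ is bounded by \eqref{eq:bv}. It has no atoms, by Lemma \ref{lema:horizontal}.

Given $F\in\C_c(I\times J)$, write $F^*(y)=\int_IF(x,y)\,G(x,y)\,dx$. Proposition \ref{prop:srb} applies to $F-F^*e$ and gives
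$$\int F\,d\mu=\int_JF^*\,d\nu=\int_I\int_JF(x,y)\,G(x,y)\,d\nu(y)\,dx.$$
Comparing with the definition of $\mu$, we obtain $\mu_x=G(x,\cdot)\,\nu$ for almost every $x$. Since $\mu_x$ is the Stieltjes measure of $A(x,\cdot)$, this is \eqref{eq:liouville}.\qed

\begin{ex}
For a Fuchsian action, $-1/(x-y)$ is an affine coordinate on $\PP^1-\{y\}$. Thus $A(x,y)=-2/(x-y)$, and $\mu=-2\,dx\,dy/(x-y)^2$ is a multiple of the Liouville current.
\end{ex}

\section{Theorem D: Derivatives of bounded variation}\label{section:bv}

The examples come from reading the SRB principle backwards. We rescale a length function so that it has entropy one, and realize it as the logarithmic derivative of an action on the circle.

Let $g$ be a Riemannian metric on $\Sigma$ with nonconstant curvature bounded above by $-\kappa^2<0$, and let $h$ be its volume entropy. If $g$ is $\C^2$-close to a hyperbolic metric, then $\kappa$ can be chosen with $\kappa/h$ close to $1$.

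Fix a point $o$ in the universal cover $\widetilde\Sigma$, and write $b_\xi(z,o)=\lim_{w\to\xi}\big(d(z,w)-d(o,w)\big)$ for the Busemann function. The Patterson--Sullivan measures $(\nu_z)$ on $\partial\widetilde\Sigma$ have full support and no atoms. They satisfy
$$\g_*\nu_z=\nu_{\g z}\qquad\text{and}\qquad d\nu_z(\xi)=e^{-h\,b_\xi(z,o)}\,d\nu_o(\xi),$$
see \cite{ledrappier}. Identify $\partial\widetilde\Sigma$ with $S^1$ so that $\nu_o$, normalized to have mass one, becomes Lebesgue measure. The resulting action $\rho_g$ is topologically conjugate to a Fuchsian one, hence maximal. It is of class $\C^1$, with
$$\log\rho_g(\g)'(\xi)=-h\,b_\xi(\g^{-1}o,o).$$
Theorem D is then a consequence of the following statement.

\begin{prop}
The derivatives of $\rho_g$ have bounded variation and are H\"older continuous with exponent $\kappa/h$. The action $\rho_g$ is not $\C^1$-conjugate to a Fuchsian action.
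\end{prop}

\begin{proof}
Fix $z\neq o$. The geodesic through $o$ and $z$ divides $\partial\widetilde\Sigma$ into two arcs. Take two points in the interior of one of them. Name them $\xi$ and $\eta$, with $\xi$ nearer to the end of the geodesic that lies beyond $o$. The rays $[z,\xi)$ and $[o,\eta)$ then cross at a point $w$, and
$$b_\xi(z,o)\geq d(z,w)-d(o,w)\geq b_\eta(z,o).$$
Thus $\xi\mapsto b_\xi(z,o)$ is monotone on each of the two arcs, so it has bounded variation.

Now let $\xi\neq\eta$ be arbitrary, and let $T$ be their Gromov product at $o$. At a point $w$, the difference of the gradients of $b_\xi$ and $b_\eta$ has norm $2\sin(\angle_w(\xi,\eta)/2)$. By comparison with curvature $-\kappa^2$, this is at most $2e^{-\kappa(T-d(o,w))}$. Integrating along $[o,z]$ gives
$$|b_\xi(z,o)-b_\eta(z,o)|\leq C_z\,e^{-\kappa T}.$$
Next let $w$ be the point of the geodesic $(\xi,\eta)$ closest to $o$, so that $d(o,w)\leq T+O(1)$. By cocompactness, both arcs bounded by $\xi$ and $\eta$ have $\nu_w$-measure at least a uniform positive constant. Their $\nu_o$-measure is therefore at least a constant times $e^{-hT}$. These two estimates give the H\"older exponent $\kappa/h$.

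Finally, the multiplier of $\rho_g(\g)$ at its attracting fixed point is $e^{-h\,\ell_g(\g)}$, where $\ell_g(\g)$ is the length of the corresponding closed geodesic. A $\C^1$ conjugacy to a Fuchsian action would make $h\,\ell_g$ the marked length spectrum of a hyperbolic metric. By the theorem of Otal \cite{otal} and Croke \cite{croke}, the metric $g$ would then have constant curvature.
\end{proof}

\end{document}
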